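# Crystalline order and the Mermin–Wagner theorem for hereditary and non-hereditary Gibbs point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a Gibbs point process with a finite-range interaction can form a crystal in the plane, and we show that the answer depends on heredity. We first prove that, for a hereditary and locally stable interaction, every planar Gibbs measure is translation invariant. The interaction may be any measurable multibody interaction: no smoothness and no pairwise structure are needed. We then construct, in every dimension $d\ge2$, a non-hereditary hardcore interaction which has finite range and is invariant under all isometries, and whose stationary Gibbs measures are all crystals. Under each of them, every point stays within a fixed small distance of an exact lattice. The Mermin–Wagner theorem therefore fails without heredity. These crystals are number rigid, they are hyperuniform in the plane, and their activity cannot be estimated.

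## 1. Introduction

Gibbs point processes are the standard models for regular point patterns, both in statistical mechanics and in spatial statistics. The strongest regularity is obtained by forbidding some configurations altogether. Such a hardcore interaction is called hereditary when deleting points from an allowed configuration always gives an allowed configuration. Hard spheres are the basic example.

Dereudre and Lavancier [6] studied interactions which lack this property, motivated by tessellations with geometric constraints [3] and by forced clustering. They extended the Campbell equilibrium equation and the pseudo-likelihood estimator by restricting both to the removable points. These tools give no information when no point is removable. Baddeley and Dereudre [1] proposed an estimator for such rigid models, but it does not estimate the activity. These works suggest that non-hereditary interactions can produce more order than hereditary ones, without saying how much more. In this paper, we settle this question for translational order in the plane.

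It is a classical principle that short-range forces cannot produce a two-dimensional crystal. It goes back to Mermin and Wagner [15] and Mermin [14]. Fröhlich and Pfister [7] proved the translation invariance of planar Gibbs measures for smooth pair potentials. Richthammer [17, 18] extended their theorem to pair potentials which can be suitably approximated by smooth ones outside a hard core, including hard discs and marked particles. For related lattice results with singular interactions or hard constraints, see [12, 16]. In the opposite direction, orientational order is known for planar models in which the points are constrained to be close to a lattice locally [8, 11]. To our knowledge, no theorem covers general multibody or merely measurable interactions, and no finite-range interaction was known to break the translation symmetry in the plane.

In Section 3, we prove that every planar Gibbs measure is stationary if the interaction is hereditary, locally stable and of finite range (Theorem 1). Earlier proofs deform the configuration slowly and estimate the change of energy. This cannot be done for an arbitrary measurable interaction, so we smooth the configuration instead of the energy. We add a small noise to each point and deform the noisy configuration. The Fisher information of the deformation is given by an exact identity, in terms of the conditional covariances of the noise. Heredity makes these covariances decay exponentially. We prove the decay by exchanging two replicas, as in [2, 20], along the clusters of a Fortuin–Kasteleyn type expansion, as in [12, 17].

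In Section 4, we show that heredity cannot be dropped (Theorem 2). We define an isotropic hardcore interaction of finite range, in which the points are grouped in small molecules placed locally like the sites of $\mathbb Z^d$. The shape of a molecule encodes a number $t>1$. In the plane, the essential rule is that each molecule must have a right or upper neighbor, with value $t'$, such that

$$t'>t+1\qquad\text{and}\qquad\text{misalignment of the two molecules}<\varepsilon t^{-3}. \tag{1}$$

The rule is local and costs a finite entropy per unit volume. It nevertheless organizes the molecules in a tree along whose branches the errors are summable, and this pins the whole configuration to a lattice. Directed trees along which a parameter degenerates were used by Zerner and Merkl [21] to construct a counterexample for random walks in a random environment.

Section 5 contains examples and statistical consequences. In particular, the crystal of Section 4 is a finite-range Gibbs process which is hyperuniform, in contrast with the results of Dereudre and Flimmel [4] for the classical short-range models. We stress that its interaction is designed for this purpose. We make no claim about orientational order for hard discs, or about translational order for the Delaunay model of [3].

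## 2. Definitions and notation

### 2.1. State spaces and reference measures

Let $d\ge2$. A configuration is a locally finite subset $\gamma$ of $\mathbb R^d$, identified with its counting measure. The space $\mathcal M(\mathbb R^d)$ of configurations carries the $\sigma$-algebra generated by the counting variables. The letter $\Lambda$ stands for a bounded Borel set, $|\Lambda|$ for its volume and $\gamma_\Lambda$ for $\gamma\cap\Lambda$. We write $B(x,r)$ for the open ball and $e_1,\dots,e_d$ for the canonical basis.

The Poisson process with intensity $z$ on $\Lambda$ is $\pi^z_\Lambda$, and $\pi_\Lambda=\pi^1_\Lambda$. A function is *local* if it depends only on $\gamma_\Lambda$ for some $\Lambda$. A probability measure is *stationary* if it is invariant under all translations.

### 2.2. Interaction

We use the framework of [6]. A *family of energies* is a collection of measurable functions $H_\Lambda:\mathcal M(\mathbb R^d)\to\mathbb R\cup\{+\infty\}$ such that, for $\Lambda\subset\Lambda'$,

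$$H_{\Lambda'}(\gamma)=H_\Lambda(\gamma)+\varphi_{\Lambda,\Lambda'}(\gamma_{\Lambda^c}), \tag{2}$$

where $\varphi_{\Lambda,\Lambda'}$ is measurable with values in $\mathbb R\cup\{+\infty\}$. A configuration is *allowed* if all its energies are finite. A point $x$ of an allowed configuration $\gamma$ is *removable* if $\gamma-\delta_x$ is allowed.

**Definition 1.** *The family $(H_\Lambda)$ is* hereditary *if $H_\Lambda(\gamma)=+\infty$ implies $H_\Lambda(\gamma+\delta_x)=+\infty$ for all $x\in\Lambda\setminus\gamma$.*

We consider the following assumptions.

H1. $H_{\Lambda+v}(\gamma+v)=H_\Lambda(\gamma)$ for all $v\in\mathbb R^d$.

H2. There is $R>0$ such that $H_\Lambda(\gamma)$ depends only on the points of $\gamma$ at distance at most $R$ from $\Lambda$.

H3. There is $K\ge0$ such that $H_\Lambda(\gamma+\delta_x)\ge H_\Lambda(\gamma)-K$ whenever $x\in\Lambda\setminus\gamma$ and $H_\Lambda(\gamma)<\infty$.

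These are translation invariance, finite range and local stability. The family is *isotropic* if H1 holds for all isometries of $\mathbb R^d$.

### 2.3. Gibbs states

Let $Z_\Lambda(\gamma_{\Lambda^c})=\int e^{-H_\Lambda(\gamma'+\gamma_{\Lambda^c})}\pi_\Lambda(\mathrm d\gamma')$. When this number is positive and finite, put

$$\Xi_\Lambda(g,\gamma)=\frac1{Z_\Lambda(\gamma_{\Lambda^c})}\int g(\gamma'+\gamma_{\Lambda^c})\,e^{-H_\Lambda(\gamma'+\gamma_{\Lambda^c})}\pi_\Lambda(\mathrm d\gamma'),$$

and put $\Xi_\Lambda(g,\gamma)=0$ otherwise.

**Definition 2.** *A probability measure $\mu$ is a* Gibbs measure *if, for every $\Lambda$ and every bounded measurable $g$,*

$$\int g\,\mathrm d\mu=\int\Xi_\Lambda(g,\gamma)\,\mu(\mathrm d\gamma). \tag{3}$$

Stationarity is not part of this definition. It suffices to check (3) for local $g$. A Gibbs measure is carried by allowed configurations. A *tail* variable is a function of $\gamma_{\Lambda^c}$ for every $\Lambda$. We use two standard facts [9, Chapter 7]. Almost every conditional law of a Gibbs measure given a tail variable is a Gibbs measure, and tail variables are almost surely constant under an extremal Gibbs measure.

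## 3. Translation invariance of hereditary Gibbs point processes in the plane

**Theorem 1.** *Let $d=2$ and let $(H_\Lambda)$ be a hereditary family of energies satisfying* H1–H3*. Then every Gibbs measure is stationary.*

It is enough to treat the translations along $e=e_1$, since the two coordinates can be exchanged. After a change of scale, which adds a multiple of $\gamma(\Lambda)$ to $H_\Lambda$, we may assume that $R\le1$. We put $z=e^K$. In this section, $C$ denotes constants which depend only on $z$.

### 3.1. The smoothed configuration

Define

$$\ell(x,\gamma)=z^{-1}\exp\big(H_{\{x\}}(\gamma)-H_{\{x\}}(\gamma+\delta_x)\big)$$

if $H_{\{x\}}(\gamma)<\infty$, and $\ell(x,\gamma)=0$ otherwise. This function takes its values in $[0,1]$, is translation invariant, and depends only on the points of $\gamma$ within distance $1$ of $x$.

Let $\Lambda=B(0,L)$, with $L$ large, and let $\omega$ be the restriction to $\Lambda^c$ of an allowed configuration. By heredity, $H_\Lambda(\omega)<\infty$. By (2), the law of the points $x_1,\dots,x_N$ in $\Lambda$ under $\Xi_\Lambda(\cdot,\omega)$ has a density with respect to $\pi_\Lambda^z$ proportional to

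$$z^{-N}e^{H_\Lambda(\omega)-H_\Lambda(\omega+\sum_i\delta_{x_i})}=\prod_{i=1}^N\mathbb 1_\Lambda(x_i)\,\ell\Big(x_i,\ \omega+\sum_{j\prec i}\delta_{x_j}\Big). \tag{4}$$

Here $j\prec i$ means that the second coordinate of $x_j$ is smaller than that of $x_i$.

Let $\kappa$ be the probability density proportional to $(1-u^2)^6$ on $[-1,1]$, and let $s=\kappa'/\kappa$. Note that $\int s^4\kappa<\infty$ and $\int|s'|\kappa<\infty$. Take independent variables $\xi_0,\xi_1,\dots$ with density $\kappa$, independent of the points. For $0<\eta<1/2$, put

$$y_i=x_i+\eta(\xi_i-\xi_0)e,\qquad 1\le i\le N. \tag{5}$$

The common term $\xi_0$ makes the weight below exactly invariant under a shift of all the $\xi_i$, in spite of the boundary condition. We write $y=\{y_1,\dots,y_N\}$ and $\xi=(\xi_0,\dots,\xi_N)$, and we denote their law by $P$ and the expectation by $E$.

Let $Q$ be the law under which $y$ is a Poisson process of intensity $z$ on $B(0,L+1)$ and the $\xi_i$ are independent with density $\kappa$. For fixed marks, (5) translates each point. Hence $P=(W/Z)\,Q$, where $W(y,\xi)$ is the product (4) evaluated at $x_i=y_i-\eta(\xi_i-\xi_0)e$, and $Z=E_QW$. The weight $W\in[0,1]$ has three properties.

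- (W1) It depends on $\xi$ only through the differences $\xi_i-\xi_j$.
- (W2) It does not increase when a marked point is added. This follows from heredity and H3.
- (W3) It is a product $\prod_{i\ge1}w_i$, where $w_i$ depends only on the marks with index in a set $N_i$. If $|y_i|\le L-3$, we call $i$ *interior* and $N_i=\{j\ge1:|y_j-y_i|\le2\}$. In this case $w_i$ does not depend on $\omega$ or $L$. Otherwise, $N_i$ also contains the index $0$.

Given $y$, the vector $\xi$ has density $W(y,\xi)/Z(y)$ with respect to $\kappa^{\otimes(N+1)}$, where $Z(y)$ is the normalizing constant.

For a bounded set $D$, we have $Z\ge E_Q[W;\,y_D=\varnothing]\ge e^{-z|D|}E_QW(y_{D^c},\xi)$. Together with (W2), this gives, for every function $b\ge0$ of the marked points in $D$,

$$E\Big[\frac{Z(y_{D^c})}{Z(y)}\Big]\le e^{z|D|}\qquad\text{and}\qquad E[b]\le e^{z|D|}E_Q[b]. \tag{6}$$

Finally, we put $s_i=s(\xi_i)$ and $C_{ij}=\operatorname{Cov}(s_i,s_j\mid y)$ for $0\le i,j\le N$.

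### 3.2. Proof of Theorem 1

The proof relies on two lemmas, which are proved in Section 3.3. Let $g\ge0$ be smooth with compact support, and put $G(y)=\exp(-\sum_ig(y_i))$.

**Lemma 1.** *Let $f$ be smooth with compact support and let $(\phi_t)$ be the flow of the vector field $fe$. Put $f_0=0$ and $f_i=f(y_i)$ for $i\ge1$. Then, for all $T\in\mathbb R$,*

$$|E\,G(\phi_Ty)-E\,G(y)|\le|T|\sqrt{I(f)},$$

*where*

$$I(f)=E\sum_{i\ge1}\big(\partial_1f(y_i)\big)^2+\frac1{2\eta^2}\,E\sum_{i,j\ge0}(f_i-f_j)^2C_{ij}. \tag{7}$$

For $a\in\mathbb Z^2$, let $\Delta_a=a+[-\frac12,\frac12)^2$.

**Lemma 2.** *There is $\eta_0>0$, independent of $L$ and $\omega$, such that for $\eta\le\eta_0$ and all $a,b\in\mathbb Z^2$ with $|a|\le L/4$,*

$$E\sum_{y_i\in\Delta_a,\ y_j\in\Delta_b}|C_{ij}|\le Ce^{-\min(|a-b|,\,L/2)},\qquad E\sum_{y_i\in\Delta_a}|C_{i0}|\le Ce^{-L/2}.$$

**Proof of Theorem 1.** Fix $\eta\le\eta_0$, $g$ and $T$. Let $\chi$ be a fixed smooth function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\beta<1$, put

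$$f(u)=\chi(\beta\log\langle u\rangle),\qquad\langle u\rangle=(1+|u|^2)^{1/2}.$$

If $|u|\le|v|$, then $|f(u)-f(v)|\le C\beta|u-v|/\langle u\rangle$, and the left-hand side vanishes when $|u|\ge e^{2/\beta}$. By (6), the mean number of points of $y$ in a unit square is at most $C$. Lemma 2 therefore gives, uniformly in $\omega$,

$$\limsup_{L\to\infty}I(f)\le\frac{C\beta^2}{\eta^2}\sum_{|a|\le e^{2/\beta}+1}\frac1{\langle a\rangle^{2}}\sum_{b\in\mathbb Z^2}(1+|a-b|)^2e^{-|a-b|}\le\frac{C\beta}{\eta^2}. \tag{8}$$

Indeed, the terms containing $e^{-L/2}$ contribute at most a polynomial in $L$ times $e^{-L/2}$. The last inequality in (8) is where $d=2$ is used.

For small $\beta$, we have $f=1$ within distance $|T|$ of the support of $g$, so that $G(\phi_Ty)=G(y+Te)$.

Now let $\gamma$ be distributed according to a Gibbs measure, and let $\gamma^\eta$ be obtained by applying (5) to all its points. Take $\omega=\gamma_{\Lambda^c}$. By (3), after integration over $\omega$, the configurations $y$ and $\gamma^\eta$ have the same law in $B(0,L-1)$. Applying Lemma 1 and letting $L\to\infty$, we obtain

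$$|\mathbb E\,G(\gamma^\eta+Te)-\mathbb E\,G(\gamma^\eta)|\le C|T|\sqrt\beta/\eta .$$

We let $\beta\to0$ and then $\eta\to0$. By dominated convergence, $\gamma+Te$ and $\gamma$ have the same Laplace functional, hence the same law. $\square$

### 3.3. Proofs of Lemmas 1 and 2

**Proof of Lemma 1.** Put

$$X=\sum_{i\ge1}a_i,\qquad a_i=\partial_1f(y_i)+\eta^{-1}f(y_i)s_i.$$

Conditionally on the points $x_i$ and on $\xi_0$, the variables $\xi_1,\dots,\xi_N$ are independent with density $\kappa$. We use the integration by parts formula $\int(u'+us)\kappa=0$ in the variable $\xi_i$ three times.

With $u=f(y_i)$, it shows that the $a_i$ are conditionally centered. With $u=f(y_i)^2s_i$, it gives the conditional second moment of $a_i$. Since the $a_i$ are conditionally independent, we get

$$E X^2=E\sum_{i\ge1}\Big(\big(\partial_1f(y_i)\big)^2-\eta^{-2}f_i^2\,s'(\xi_i)\Big). \tag{9}$$

With $u=f(y_i)G(\phi_ty)$, and using the group property of the flow, it gives

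$$\frac{\mathrm d}{\mathrm dt}E\,G(\phi_ty)=-E\big[G(\phi_ty)X\big]=-E\big[G(\phi_ty)\,E(X\mid y)\big].$$

Since $0\le G\le1$, it remains to prove that $E[E(X\mid y)^2]=I(f)$. As in the missing information principle [13], we write this quantity as $EX^2-E\operatorname{Var}(X\mid y)$.

By (W1), the integral $\int W(y,\xi)\,\Phi(\xi_0+c,\dots,\xi_N+c)\,\mathrm d\xi$ does not depend on $c$, for any compactly supported $C^1$ function $\Phi$. We differentiate at $c=0$, first with $\Phi=\prod_j\kappa(\xi_j)$ and then with $\Phi=\kappa'(\xi_i)\prod_{j\ne i}\kappa(\xi_j)$. This yields

$$\sum_{j\ge0}E(s_j\mid y)=0\qquad\text{and}\qquad E(s'(\xi_i)\mid y)+\sum_{j\ge0}E(s_is_j\mid y)=0 .$$

Hence $\sum_{j\ge0}C_{ij}=-E(s'(\xi_i)\mid y)$, and

$$\eta^2\operatorname{Var}(X\mid y)=\sum_{i,j\ge0}f_if_jC_{ij}=-\sum_{i\ge1}f_i^2E(s'(\xi_i)\mid y)-\frac12\sum_{i,j\ge0}(f_i-f_j)^2C_{ij}.$$

When we subtract the expectation of $\operatorname{Var}(X\mid y)$ from (9), the terms containing $s'$ cancel and we obtain (7). $\square$

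**Proof of Lemma 2.** *Step 1: two replicas.* Given $y$, let $\tilde\xi$ be an independent copy of $\xi$, and put $\tilde s_i=s(\tilde\xi_i)$ and $A_i=w_i(\xi)w_i(\tilde\xi)$.

If $i$ is interior, let $m_i$ be the smallest value taken by $A_i$ when $\xi_j$ and $\tilde\xi_j$ are exchanged for $j$ in an arbitrary subset of $N_i$. Otherwise, let $m_i=0$. With independent uniform variables $U_i$ on $[0,1]$, we call $i$ *active* if $U_iA_i>m_i$. Given $y$, the joint density of $\xi$, $\tilde\xi$ and the active set $\mathcal A$ is proportional to

$$\prod_{j\ge0}\kappa(\xi_j)\kappa(\tilde\xi_j)\prod_{i\in\mathcal A}(A_i-m_i)\prod_{i\notin\mathcal A}m_i. \tag{10}$$

Connect two indices when they belong to a common set $N_k$ with $k\in\mathcal A$, and write $i\leftrightarrow j$ when $i$ and $j$ are in the same connected component. The numbers $m_k$ are invariant under all exchanges. The number $A_k$ is invariant if the replicas are exchanged on all of $N_k$ or on none of it. Hence (10) is invariant when the replicas are exchanged on the component of $i$. This exchange changes the sign of $s_i-\tilde s_i$, so

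$$C_{ij}=\tfrac12E\big[(s_i-\tilde s_i)(s_j-\tilde s_j)\,\mathbb 1_{i\leftrightarrow j}\mid y\big]. \tag{11}$$

*Step 2: active points are rare under the reference law.* Let $c\in\mathbb Z^2$ with $|c|\le L-5$, and let $D_c$ be the square of side $5$ centered at $c$. The event $B_c$ that $\Delta_c$ contains an active point depends only on the points in $D_c$ and on their marks $(\xi_j,\tilde\xi_j,U_j)$.

Extend $Q$ by making all these marks independent, and let $q(\eta)=Q(B_c)$. By H1 and (W3), this number does not depend on $c$, $L$ or $\omega$. We claim that $q(\eta)\to0$ as $\eta\to0$.

By dominated convergence, we may fix the number $n$ of points in $D_c$. Their positions $y$ are then uniform on $D_c^n$. For $y_i\in\Delta_c$, we have $w_i(\xi)=\ell_i\big((y_j-\eta\xi_je)_{j\le n}\big)$, where

$$\ell_i(y)=\ell\Big(y_i,\sum_{j\prec i}\delta_{y_j}\Big)$$

is a bounded Borel function on $\mathbb R^{2n}$. Translations act continuously on $L^1_{\rm loc}(\mathbb R^{2n})$. We apply this fact to $\ell_i$ and to $\mathbb 1_{\ell_i>0}$. For each of the finitely many vectors $\zeta$ obtained by mixing the coordinates of $\xi$ and $\tilde\xi$, it gives

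$$w_i(\zeta)\to\ell_i(y)\qquad\text{and}\qquad\mathbb 1_{w_i(\zeta)>0}\to\mathbb 1_{\ell_i(y)>0}$$

in probability. On $\{\ell_i(y)>0\}$ we thus have $m_i/A_i\to1$, and on $\{\ell_i(y)=0\}$ the probability that $A_i>0$ tends to $0$. The claim follows.

*Step 3: active points are rare under $P$.* Take $n$ sites $c$ as in Step 2 whose squares $D_c$ are disjoint. Let $D$ be the union of these squares and $B$ the intersection of the events $B_c$.

Let $b(y,\xi,U)$ be the probability of $B$ when the $\tilde\xi_j$ are drawn independently from $\kappa$. It depends only on the marked points in $D$, and $E_Qb=q(\eta)^n$. By (W2), the conditional density of $(\tilde\xi_j)_{y_j\in D}$ given $y$, with respect to the product measure, is at most $\rho=Z(y_{D^c})/Z(y)$. Therefore,

$$P(B\mid y,\xi,U)\le\min(1,\rho b)\le\sqrt{\rho b}.$$

The Cauchy–Schwarz inequality and (6) give

$$P(B)\le(E\rho)^{1/2}(Eb)^{1/2}\le\big(e^{25z}q(\eta)^{1/2}\big)^n. \tag{12}$$

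*Step 4: conclusion.* Suppose that a point of $\Delta_a$ is connected to a point of $\Delta_b$, and put $r=\min(|a-b|,L/2)$. If it is connected to the index $0$, put $r=L/2$ instead. In both cases, there is a chain of active points with steps at most $4$, which starts within distance $2$ of $\Delta_a$ and reaches distance $r-C$ from $a$. We stop the chain there, so that all its points are interior.

After erasing loops, we obtain $m\ge r/8-C$ distinct sites $c_1,\dots,c_m$ at which $B_c$ occurs. The first is within sup-norm distance $5$ of $a$, and each of the others is within sup-norm distance $5$ of the previous one. There are at most $121^m$ such sequences. Each contains at least $m/81$ sites whose squares $D_c$ are disjoint. By (12) and Step 2, we can choose $\eta_0$ so that, for $\eta\le\eta_0$, the connection has probability at most $Ce^{-2r}$.

By (6), the fourth moments of $\sum_{y_i\in\Delta_a}|s_i-\tilde s_i|$ are bounded by $C$, uniformly in $a$. The same holds for $|s_0-\tilde s_0|$, because $\xi_0$ has density $\kappa$. The lemma now follows from (11) and Hölder's inequality. $\square$

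## 4. Crystalline order for non-hereditary Gibbs point processes

In this section, the dimension $d\ge2$ is arbitrary, $\varepsilon=1/(100d^2)$ and $\|\cdot\|$ is the operator norm.

### 4.1. The interaction

Let $M$ and $\lambda$ be positive constants. A *molecule* $m$ is a set of $d+1$ points $x,x_1,\dots,x_d$ such that the matrix with columns $x_j-x$ equals $\lambda FU$, where $F$ is orthogonal and $U$ is upper triangular with

$$Mj<U_{jj}<Mj+1\qquad\text{and}\qquad0<U_{jk}<1\quad(j<k).$$

A simplex with orthogonal edges of lengths $1,\dots,d$ at one vertex has no symmetry. We can therefore fix $M$ so large that a set of points is a molecule for at most one labeling. We then fix $\lambda$ so small that molecules have diameter less than $\varepsilon$.

By uniqueness of the QR decomposition, a molecule has a well-defined *anchor* $x$, a *frame* $F$ and *clocks* $t_{jk}=1/U_{jk}\in(1,\infty)$, $j<k$. In the plane, a molecule is a small triangle and there is a single clock. For two molecules $m,m'$ and $e\in\{\pm e_1,\dots,\pm e_d\}$, we define the misalignment

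$$\Delta_e(m,m')=|x'-x-Fe|+\|F'-F\|.$$

A molecule $m\subset\gamma$ is *correct* if the following three rules hold.

S1. The cube $x+F(-\frac34,\frac34)^d$ contains no point of $\gamma\setminus m$.

S2. For each $e\in\{\pm e_1,\dots,\pm e_d\}$, there is a molecule $m'\subset\gamma$ with $\Delta_e(m,m')<\varepsilon$.

S3. For each $j<k$, there are $e\in\{e_j,e_k\}$ and a molecule $m'\subset\gamma$ with

$$t'_{jk}>t_{jk}+1\qquad\text{and}\qquad\Delta_e(m,m')<\varepsilon\,t_{jk}^{-3}.$$

We say that $\gamma$ has a *defect* at $u\in\mathbb R^d$ if $B(u,\sqrt d)$ contains no point of $\gamma$, or contains a point which belongs to no correct molecule. This depends only on $\gamma\cap B(u,3\sqrt d)$. For an activity $z>0$, we put

$$H^z_\Lambda(\gamma)=\begin{cases}+\infty&\text{if $\gamma$ has a defect within distance $3\sqrt d$ of $\Lambda$,}\\-\gamma(\Lambda)\log z&\text{otherwise.}\end{cases} \tag{13}$$

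This family satisfies (2). It is isotropic and satisfies H1–H3, with $R=6\sqrt d$ and $K=|\log z|$. Of the assumptions of Theorem 1, only heredity fails.

**Theorem 2.** *Let $d\ge2$ and $z>0$.*

(i) *The family $(H^z_\Lambda)$ has a stationary Gibbs measure with finite specific entropy.*

(ii) *Let $\mu$ be any stationary probability measure carried by allowed configurations. There is a tail variable $\mathbb L(\gamma)$, whose values are isometric copies of $\mathbb Z^d$, such that $\mu$-almost surely each ball $B(v,\frac1{10})$, $v\in\mathbb L(\gamma)$, contains exactly $d+1$ points of $\gamma$, and $\gamma$ has no other point.*

(iii) *For every isometric copy $\mathbb L$ of $\mathbb Z^d$, there is a Gibbs measure under which the conclusion of* (ii) *holds with the deterministic lattice $\mathbb L$. No extremal Gibbs measure is stationary.*

**Remark 1.** Part (ii) concerns all stationary states, so the order is not an effect of special boundary conditions. It persists for any other energy with the same allowed configurations. It also implies Bragg peaks. If $\nu$ is a unit vector along an axis of $\mathbb L(\gamma)$, then, for every $\Lambda$,

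$$\Big|\sum_{x\in\gamma_\Lambda}e^{2\pi i\,\nu\cdot x}\Big|\ge\cos(\pi/5)\,\gamma(\Lambda).$$

### 4.2. Structure of the allowed configurations

We need an elementary fact on coalescing paths; see Chaika and Krishnan [5] for general results of this kind. An *arrow field* is a map $A:\mathbb Z^2\to\mathbb Z^2$ with $A(n)-n\in\{e_1,e_2\}$. The *height* of a site is

$$h(n)=\sup\{l\ge0:n\in A^l(\mathbb Z^2)\}.$$

**Lemma 3.** *If the random field $(A(n)-n)_{n\in\mathbb Z^2}$ is stationary, then, for every $l\ge1$,*

$$\mathbb P\big(A^l(0)\ne A^l(e_1-e_2)\big)=\mathbb P(h(0)\ge l). \tag{14}$$

*In particular, if the heights are almost surely finite, then any two forward paths merge almost surely.*

**Proof.** Let $n_i=(i,-i)$. The first coordinate of $A^l(n_i)$ is non-decreasing in $i$ and belongs to $[i,i+l]$. Hence the number of distinct sites among $A^l(n_0),\dots,A^l(n_N)$ is

$$1+\#\{0\le i<N:A^l(n_i)\ne A^l(n_{i+1})\}.$$

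It also differs by at most $2l$ from the number of sites $(i,l-i)$, $0\le i\le N$, with height at least $l$. We take expectations, divide by $N$ and let $N\to\infty$ to get (14).

If the heights are finite, (14) shows that paths starting from consecutive sites of an antidiagonal merge. The last statement follows, since any two paths eventually visit a common antidiagonal. $\square$

**Proof of Theorem 2(ii).** *Step 1: labeling.* By S1, an allowed configuration splits into disjoint molecules whose anchors are at distance at least $3/4$ from each other. The molecule $m'$ in S2 is therefore unique, and we denote it by $m_e$.

The anchor of $(m_e)_{e'}$ is within $3\varepsilon$ of $x+Fe+Fe'$. Hence $(m_e)_{-e}=m$ and $(m_e)_{e'}=(m_{e'})_e$. The maps $m\mapsto m_{e_j}$ are thus commuting bijections. Starting from a molecule $m(0)$, they define molecules $m(n)$, $n\in\mathbb Z^d$, with anchors $x(n)$, frames $F(n)$ and clocks $t_{jk}(n)$. We do not yet know that these molecules are distinct.

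We work under the Palm distribution of $\mu$ with respect to the anchors, with $m(0)$ anchored at the origin. A translation-covariant bijection of the points of a stationary point process preserves its Palm distribution (Mecke's theorem; see [10]). The configuration seen from $m(n)$ is therefore a stationary field indexed by $n\in\mathbb Z^d$.

*Step 2: one lattice plane.* Fix $j<k$ and a coset $\mathcal P$ of $\mathbb Ze_j+\mathbb Ze_k$, and write $t=t_{jk}$. For $n\in\mathcal P$, put $A(n)=n+e_j$ if S3 holds at $m(n)$ with $e=e_j$, and $A(n)=n+e_k$ otherwise. This is a stationary arrow field with $t(A(n))>t(n)+1$. Consequently, $h(n)<t(n)<\infty$, and all forward paths merge by Lemma 3.

Let $n_l=A^l(n)$ and $t=t(n)$. Then $t(n_l)\ge t+l$. By S3, the frames $F(n_l)$ converge to an orthogonal matrix $F^{\mathcal P}$, and

$$\|F(n_l)-F^{\mathcal P}\|\le\varepsilon\sum_{i\ge l}(t+i)^{-3}. \tag{35}$$

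The limit does not depend on $n\in\mathcal P$, because the paths merge. Using S3 again, together with (35),

$$\sum_{l\ge0}\big|x(n_{l+1})-x(n_l)-F^{\mathcal P}(n_{l+1}-n_l)\big|\le\varepsilon\sum_{i\ge0}\frac{1+(i+1)}{(t+i)^{3}}\le2\varepsilon\sum_{i\ge0}\frac1{(t+i)^{2}}\le4\varepsilon .$$

Hence $x(n_l)-F^{\mathcal P}n_l$ converges, to a limit which again does not depend on $n$. For all $n,n'\in\mathcal P$, we obtain

$$|x(n)-x(n')-F^{\mathcal P}(n-n')|\le8\varepsilon\qquad\text{and}\qquad\|F(n)-F^{\mathcal P}\|\le2\varepsilon/t_{jk}(n). \tag{15}$$

*Step 3: the whole lattice.* By (15), $x(n+le_j)/l\to F^{\mathcal P}e_j$ as $l\to\infty$, for $n\in\mathcal P$. This limit does not depend on $n\in\mathbb Z^d$, since neighboring anchors are at distance less than $2$. We call it $\nu_j$. Any two of the vectors $\nu_1,\dots,\nu_d$ are columns of a common matrix $F^{\mathcal P}$, so they are the columns of an orthogonal matrix $F_\infty$.

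Changing the coordinates of $n$ one at a time in (15), we get, for all $n,n'\in\mathbb Z^d$,

$$|x(n)-x(n')-F_\infty(n-n')|\le8d\varepsilon\qquad\text{and}\qquad\|F(n)-F_\infty\|\le2\sqrt d\,\varepsilon .$$

Define

$$\alpha_j=\limsup_{|n|\to\infty}\,(\nu_j\cdot x(n)-n_j)\qquad\text{and}\qquad\mathbb L(\gamma)=F_\infty(\alpha+\mathbb Z^d).$$

All the points of $m(n)$ are within $(8d^{3/2}+1)\varepsilon<1/10$ of $F_\infty(\alpha+n)$. In particular, the molecules $m(n)$ are distinct. Their cubes in S1 cover $\mathbb R^d$, because $\frac12+\frac1{10}+d\varepsilon<\frac34$. Hence $\gamma$ has no other point.

These properties are translation invariant and hold almost surely under the Palm distribution. They therefore hold $\mu$-almost surely, since an allowed configuration is not empty.

It remains to check that $\mathbb L(\gamma)$ is a tail variable. By (15), $\nu_j$ and $\nu_k$ are the limits of $Fe_j$ and $Fe_k$ along any sequence of molecules with $t_{jk}\to\infty$. Such sequences exist, and they leave every bounded set. The numbers $\nu_j\cdot x$ modulo $1$, where $x$ runs over the anchors, lie in a short arc of the circle, and $\alpha_j$ modulo $1$ is their upper limit as $|x|\to\infty$. Thus $\mathbb L(\gamma)$ can be read from $\gamma_{\Lambda^c}$ for any $\Lambda$. This description also shows that $\mathbb L(\gamma+v)=\mathbb L(\gamma)+v$. $\square$

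### 4.3. Existence of Gibbs measures

The rules force arbitrarily precise alignments, so we must check that they leave enough room. We use the following result of Georgii and Zessin [19, Proposition 2.6]. The *specific entropy* of a stationary measure is the limit, over large cubes $\Lambda$, of its relative entropy with respect to $\pi_\Lambda$ divided by $|\Lambda|$. Any sequence of stationary measures with specific entropy at most $C$ has a subsequence along which the integrals of all bounded local functions converge. The limit is a stationary measure with specific entropy at most $C$.

**Proof of Theorem 2(i).** Here $c$ and $C$ denote positive constants depending on $d$ and $z$.

For each $j<k$, and in each coset of $\mathbb Ze_j+\mathbb Ze_k$, take an arrow field with independent fair choices between $e_j$ and $e_k$. Let $h_{jk}(v)$ be the height of $v\in\mathbb Z^d$. Until they merge, the difference of two neighboring paths is a lazy simple random walk started at $1$. By (14), $\mathbb P(h_{jk}(v)\ge l)\le Cl^{-1/2}$. Putting

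$$\tau_{jk}(v)=2h_{jk}(v)+2\qquad\text{and}\qquad\tau(v)=\max_{j<k}\tau_{jk}(v),$$

we therefore have $\mathbb E\log\tau(v)<\infty$.

Let $S_v$ be the set of molecules such that

$$|x-v|+\|F-\mathrm{Id}\|<\tfrac\varepsilon4\,\tau(v)^{-3}\qquad\text{and}\qquad\tau_{jk}(v)-1<t_{jk}<\tau_{jk}(v)\quad(j<k).$$

We claim that any configuration made of one molecule from each $S_v$ is allowed. Rule S1 and the absence of empty balls are clear. If $m\in S_v$ and $m'\in S_{v+e}$, then

$$\Delta_e(m,m')\le\tfrac\varepsilon4\big(2\tau(v)^{-3}+\tau(v+e)^{-3}\big),$$

which gives S2. If $v+e$ is the image of $v$ by the arrow field of type $(j,k)$, then $\tau_{jk}(v+e)\ge\tau_{jk}(v)+2$. Hence $t'_{jk}>t_{jk}+1$ and $\Delta_e(m,m')\le\frac{3\varepsilon}4\tau_{jk}(v)^{-3}<\varepsilon t_{jk}^{-3}$, which is S3.

In the coordinates $(x,F,U)$, the Lebesgue measure on molecules has a density bounded below with respect to $\mathrm dx\,\mathrm dF\,\mathrm dU$, where $\mathrm dF$ is the Haar measure. Thus $S_v$ has measure at least $c\,\tau(v)^{-C}$.

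Let $\Lambda_n=[-n-\frac12,n+\frac12)^d$. For each $n$, choose a realization of the arrows for which all heights are finite and $\sum_{v\in\Lambda_n}\log\tau(v)\le C|\Lambda_n|$. Let $\omega_n$ consist of one molecule from each $S_v$ with $v\notin\Lambda_n$. Then

$$Z_{\Lambda_n}(\omega_n)\ge e^{-|\Lambda_n|}\prod_{v\in\Lambda_n\cap\mathbb Z^d}c\,z^{d+1}\tau(v)^{-C}\ge e^{-C|\Lambda_n|}.$$

By S1, a configuration of finite energy has at most $C|\Lambda_n|$ points in $\Lambda_n$. The restriction of $\Xi_{\Lambda_n}(\cdot,\omega_n)$ to $\Lambda_n$ therefore has density at most $e^{C|\Lambda_n|}$ with respect to $\pi_{\Lambda_n}$.

We tile $\mathbb R^d$ with independent copies of this restriction and apply a uniform random translation. The resulting stationary measure $\mu_n$ has specific entropy at most $C$. Let $\mu$ be a limit point of $(\mu_n)$.

Let $g$ be bounded and local. By H2, so is $\Xi_\Lambda(g,\cdot)$. By (2), these two functions have the same integral under $\Xi_{\Lambda_n}(\cdot,\omega_n)$ whenever $\Lambda\subset\Lambda_n$. With probability $1-O(1/n)$, the set $\Lambda$ and the regions on which the two functions depend lie in a single tile. Hence their integrals under $\mu_n$ differ by $O(1/n)$, and $\mu$ satisfies (3). $\square$

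**Proof of Theorem 2(iii).** Condition the measure given by (i) on the tail variable $\mathbb L(\gamma)$. Almost every conditional law is a Gibbs measure under which the conclusion of (ii) holds with a deterministic lattice. By isotropy, its image under an isometry is again a Gibbs measure, so every lattice $\mathbb L$ is attained.

If an extremal Gibbs measure were stationary, then $\mathbb L(\gamma)$ would be almost surely constant. This constant lattice would be invariant under all translations, which is impossible. $\square$

## 5. Examples

### 5.1. Hereditary models in the plane

Theorem 1 applies to every locally stable, translation-invariant Markov point process in the plane. This includes the Strauss model and the hard sphere model with a step interaction of [6], which were covered by [17]. It also includes multibody models such as the triplet and saturation processes, and hard cores given by an arbitrary bounded symmetric Borel set.

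It applies as well to the pair potential $\mathbb 1_A(|x|)$, where $A$ is a dense open subset of $(0,1)$ of measure $1/2$. Every continuous majorant of this potential is at least $1$ on the unit disc, so it cannot be approximated from above by smooth functions.

Asymptotic results in spatial statistics, such as the consistency theorems of [6], are stated for stationary Gibbs measures. For the planar models above, this restriction is automatically satisfied. Moreover, each extremal Gibbs measure is stationary with a trivial tail, hence mixing.

### 5.2. The non-hereditary crystal

The model of Section 4 shows what can happen in the case left open in [6], where no point is removable.

**Proposition 1.** *Let $\mu$ be a stationary Gibbs measure for $(H^z_\Lambda)$.*

(a) *Almost surely, no point is removable.*

(b) *The measure $\mu$ is number rigid: for every $\Lambda$, $\gamma(\Lambda)$ is almost surely a function of $\gamma_{\Lambda^c}$.*

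(c) *The measure $\mu$ is a Gibbs measure for $(H^{z'}_\Lambda)$, for every $z'>0$. In particular, there is no consistent estimator of the activity.*

(d) *If $d=2$, then $\mu$ is hyperuniform: for every $C^2$ function $g$ with compact support,*

$$\operatorname{Var}_\mu\Big(\sum_{x\in\gamma}g(x/L)\Big)=o(L^2)\qquad\text{as }L\to\infty.$$

**Proof.** If a point is removed, then by S1 the other points of its molecule no longer belong to any molecule. This proves (a).

The configuration $\gamma_{\Lambda^c}$ determines $\mathbb L(\gamma)$. It then determines how many of the $d+1$ points of each ball $B(v,\frac1{10})$ lie in $\Lambda$, which proves (b).

By (b), the kernel $\Xi_\Lambda(\cdot,\gamma)$ is almost surely concentrated on a single value of the number of points in $\Lambda$. Changing $z$ to $z'$ multiplies its density by $(z'/z)^{\gamma(\Lambda)}$, which is then a constant. The kernel is unchanged, and (c) follows.

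For (d), let $v(x)$ be the site of $\mathbb L(\gamma)$ closest to $x$, and consider the stationary vector-valued random measure

$$V=\sum_{x\in\gamma}(x-v(x))\,\delta_{v(x)}.$$

Its variation on unit squares is uniformly bounded. Taylor's formula and the midpoint rule give

$$\sum_{x\in\gamma}g(x/L)=3L^2\int g+\frac1L\int\nabla g(v/L)\cdot V(\mathrm dv)+O(1),$$

with a deterministic bound on the remainder. We apply the mean ergodic theorem, approximating $\nabla g$ uniformly by step functions. It shows that $L^{-2}\int\nabla g(v/L)\cdot V(\mathrm dv)$ converges in $L^2(\mu)$ to $(\int\nabla g)\cdot\bar V$, where $\bar V$ is the conditional intensity of $V$ given the invariant events. Since $\int\nabla g=0$, the middle term is $o(L)$ in $L^2(\mu)$. $\square$

Part (c) shows that the inability to estimate the activity, noted in [1] for one estimator, can be intrinsic to a non-hereditary model.
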